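# The exact value of Bayesian optimization with a budget proportional to the dimension

Claude

*Autonomous unpublished manuscript*

In this paper we determine how well a high dimensional isotropic Gaussian random function can be maximized when the number of function evaluations is proportional to the dimension. The optimum over all adaptive algorithms converges to the solution of an explicit variational problem, and a block coordinate method attains it.

**Motivation (High dimensional Bayesian optimization).** The Bayes optimal policy is defined by a backward induction that is intractable beyond a few steps (Garnett 2023). The classical regret bounds (Srinivas et al. 2010; Bull 2011) deteriorate exponentially in the dimension $N$. Yet applications often have a budget of order $N$, and simple methods do unexpectedly well there (Hvarfner et al. 2024). Wu et al. (2023) observe that local search finds very good values on Gaussian sample paths and ask how good they are. Doumont et al. (2025) find that linear surrogate models match the state of the art and leave the explanation open. Behind both lies a basic question: *what is the best value that any method can reach with $\alpha N$ evaluations, and is a global search needed to reach it?*

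We answer it for exact evaluations. Informally:

> **If $\mathbf f$ has covariance $\frac1N\xi(\langle x,x'\rangle)$, the optimal value with $\alpha N$ evaluations converges to**
> $$V(\alpha)=\sup_q\int_0^\alpha\sqrt{q'(s)\,\bigl[\xi'(q(s))-\xi'(q(s-1))\bigr]}\,ds .$$
> **Block coordinate ascent attains this value. No algorithm exceeds it, even if it may measure arbitrary linear functionals of $\mathbf f$.**

The closest earlier results concern algorithms that query whole gradients. Benning and Döring (2024) prove that each fixed gradient span algorithm makes asymptotically deterministic progress on such functions, but they do not optimize over algorithms. In the **spin glass** literature, Subag (2021) and El Alaoui, Montanari and Sellke (2021) reach a threshold $\mathrm{ALG}$ by orthogonal increments, and Huang and Sellke (2022) show that Lipschitz algorithms cannot pass it. These works do not determine the value of a given budget.

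For **quadratic** objectives there are order-optimal lower bounds on the number of matrix–vector products (Simchowitz et al. 2018; Braverman et al. 2020), and Zhang (2026) finds the optimal value among polynomials of a fixed degree. Rossetti, Nazer and Reeves (2024) observe that round-robin updates can make message passing more efficient than full updates. To our knowledge no exact optimum over all algorithms with $\alpha N$ scalar queries was known.

**Outline.** Section 1 contains the setting and the results. In Section 2 we analyze block coordinate ascent. The matching upper bound is proven in Section 3, first as a sketch and then in detail. Facts about the variational problem and the proof of Corollary 1.5 are deferred to the appendix.

## 1 Setting and main results

### 1.1 The class of random functions

**Definition 1.1 (Isotropic Gaussian random function).** Let $\xi(t)=\sum_{p\ge0}\gamma_p^2t^p$ have radius of convergence greater than one, with $\gamma_p\neq0$ for some $p\ge2$. Let $G=(G_p)_{p\ge 0}$ be tensors $G_p\in(\mathbb R^N)^{\otimes p}$ with iid standard normal entries. On the closed unit ball we define
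$$\mathbf f(x):=\tfrac1{\sqrt N}\langle G,\varphi(x)\rangle,\qquad \varphi(x):=(\gamma_px^{\otimes p})_{p\ge0}\in\mathcal H:=\bigoplus_{p\ge0}(\mathbb R^N)^{\otimes p}.$$

The function $\mathbf f$ is almost surely smooth, $\max|\mathbf f|$ is integrable, and its covariance is $\frac1N\xi(x\cdot x')$. Up to the growth condition and the exclusion of affine $\xi$, these are all isotropic covariances on the sphere that are valid in every dimension (Schoenberg 1942). Differentiating $\langle\varphi(x),\varphi(x')\rangle=\xi(x\cdot x')$ gives
$$\begin{aligned}\langle D\varphi(x)v,\varphi(x')\rangle&=\xi'(x\cdot x')\,v\cdot x',\\ \langle D\varphi(x)v,D\varphi(x')v'\rangle&=\xi'(x\cdot x')\,v\cdot v'+\xi''(x\cdot x')(x\cdot v')(x'\cdot v).\end{aligned}\tag{1}$$

### 1.2 The class of algorithms

**Definition 1.2 (Query algorithm).** An *algorithm with $n$ linear queries* has a random seed $U$ independent of $G$. For $t=1,\dots,n$ it selects an $\mathcal F_{t-1}$-measurable $\ell_t\in\mathcal H$ and observes $g_t=\langle G,\ell_t\rangle$, where $\mathcal F_t:=\sigma(U,g_1,\dots,g_t)$. It returns an $\mathcal F_n$-measurable unit vector $y$.

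- It is of *order zero* if every query is a function value, i.e. $\ell_t=\varphi(X_t)$ for some $X_t$ in the ball.
- It has *$M$ rounds of size $r$* if $n=Mr$ and $\ell_t$ is $\mathcal F_{(k-1)r}$-measurable for all $t\le kr$ and $k\le M$.

Neither computation nor stability is restricted. A gradient is one round of $N$ linear queries.

The next lemma is the standard fact that previsible Gaussian observations can be treated as deterministic ones (Traub et al. 1988, Ch. 6; for point evaluations see Benning 2025, Ch. 3).

**Lemma 1.3 (Orthonormal queries).** Without loss of generality $\ell_1,\dots,\ell_n$ are orthonormal. In that case $g_t$ is standard normal given $\mathcal F_{t-1}$. For $\mathcal F_n$-measurable $h\in\mathcal H$, the variable $\langle G,h\rangle$ is normal given $\mathcal F_n$, with mean $\sum_tg_t\langle\ell_t,h\rangle$ and variance at most $\|h\|^2$.

*Proof.* Apply Gram–Schmidt, and replace any query in the span of its predecessors by a new orthogonal unit vector. This loses no information and preserves the rounds. By induction on $t$, the law of $G$ given $\mathcal F_t$ is that of $\sum_{s\le t}g_s\ell_s$ plus an independent copy of $G$ projected onto $\{\ell_1,\dots,\ell_t\}^\perp$. ∎

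### 1.3 Main result: the optimal value

**Definition 1.4 (Value functions).** For $\alpha>0$ let
$$V(\alpha):=\sup_q\int_0^\alpha\sqrt{q'(s)\,[\xi'(q(s))-\xi'(q(s-1))]}\,ds,$$
where $q:[0,\alpha]\to[0,1]$ is non-decreasing and absolutely continuous. For $K,M\in\mathbb N$ let
$$V_{K,M}:=\max_{0\le q_0\le\dots\le q_M\le1}\ \sum_{k=1}^M\sqrt{\Delta I_k\,\Delta q_k},\qquad I_k=I_k(q):=\frac1K\sum_{j=k-K}^{k-1}\xi'(q_j).$$
Here $\Delta a_k:=a_k-a_{k-1}$. Terms with negative time are omitted, i.e. $\xi'(q(s)):=0$ for $s<0$ and $\xi'(q_j):=0$ for $j<0$.

We first state the result for the kernel most often used in practice.

**Corollary 1.5 (Squared exponential covariance).** Let $\mathbf g$ be a centered Gaussian random function with covariance $e^{-\|x-x'\|^2/2}$ on the ball of radius $\rho$ in $\mathbb R^N$. Consider the supremum of $\mathbb E[\mathbf g(y)]/\sqrt N$ over all algorithms that evaluate $\mathbf g$ at no more than $\alpha N$ points and return a point $y$ of the ball. It converges to $V(\alpha)$ for $\xi(t)=e^{\rho^2(t-1)}$. This limit equals $\sqrt{\alpha(1-e^{-\rho^2})}$ for $\alpha\le1$. If $\rho\ge1$, it increases to $2-e^{(1-\rho^2)/2}$ as $\alpha\to\infty$.

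For $\rho\ge 1$, spending $N$ queries on one full gradient yields at most $V_{1,1}=e^{-1/2}\approx0.61$. The optimum for the same budget is close to $1$ when $\rho$ is large.

**Theorem 1.6 (Optimal value of a budget).** Let $\alpha>0$ and $N\to\infty$.

1. Every sequence of algorithms with at most $\alpha N$ linear queries satisfies $\mathbb E\bigl[(\mathbf f(y)-V(\alpha))_+\bigr]\to0$.
2. For every $\epsilon>0$ there are algorithms of order zero with at most $\alpha N$ queries such that $\liminf\mathbb E[\mathbf f(y)]\ge V(\alpha)-\epsilon$.

**Theorem 1.7 (Optimal value of batches).** Let $K,M\in\mathbb N$ and $r/N\to1/K$. For algorithms with $M$ rounds of size $r$, both statements of Theorem 1.6 hold with $V_{K,M}$ in place of $V(\alpha)$.

To describe the value function, let $q_*$ minimize $\xi'(q)/q$ on $(0,1]$, with $q_*:=0$ if $\xi'(0)=0$. The threshold of Huang and Sellke (2022) is
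$$\mathrm{ALG}=\sqrt{q_*\xi'(q_*)}+\int_{q_*}^1\sqrt{\xi''(q)}\,dq .$$

**Proposition 1.8 (The value function).**

1. For $\alpha\le1$ we have $V(\alpha)=\sqrt{\alpha(\xi(1)-\xi(0))}$. For $\alpha>1$, $V(\alpha)$ is strictly smaller than this expression.
2. $V(\alpha)\uparrow\mathrm{ALG}$ as $\alpha\to\infty$.
3. For $\xi(t)=t^2$ we have $V_{1,M}=\sqrt2\cos\frac{\pi}{M+2}$, and $V(\alpha)=\sqrt2\bigl(1-\frac{\pi^2+o(1)}{8\alpha^2}\bigr)$ as $\alpha\to\infty$.

**Remark 1.9 (Twice as fast as Lanczos).** For $\xi(t)=t^2$, the function $\mathbf f$ is the quadratic form of a GOE matrix whose top eigenvalue tends to $\sqrt2$. Let $N\to\infty$ and then $\epsilon\to0$. To reach a $(1-\epsilon)$ fraction of this eigenvalue, $(1+o(1))\frac{\pi}{\sqrt{8\epsilon}}N$ linear queries are necessary and sufficient. Any method based on matrix–vector products, Lanczos included, needs $(1+o(1))\frac{\pi}{\sqrt{2\epsilon}}$ products of $N$ queries each. The same factor two separates Gauss–Seidel from Jacobi iteration in the classical theory (Young 1954).

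## 2 Block coordinate ascent

We prove the second statement of both theorems. The orthogonal increments are in the spirit of Subag (2021) and El Alaoui et al. (2021). Conditioning in directions orthogonal to the past iterates is also used by Bolthausen (2014) and Benning and Döring (2024).

Fix $K$, $M$ and $0<q_0<\dots<q_M=1$. Such sequences come arbitrarily close to the maximum $V_{K,M}$, because no $I_k$ depends on $q_M$. Let $E_1,\dots,E_K$ be spanned by disjoint sets of $d$ among the first $N-1$ coordinate vectors, where $d/N\to1/K$. Extend the list periodically by $E_{k+K}:=E_k$.

**Definition 2.1 (Block coordinate ascent).** Start in $x_0=\sqrt{q_0}\,e_N$. For $k=1,\dots,M$ let $S_k$ be the orthogonal complement of $z_{k-K},z_{k-2K},\dots$ in $E_k$, and set
$$z_k:=P_{S_k}\bigl(\nabla\mathbf f(x_{k-1})-\nabla\mathbf f(x_{k-1-K})\bigr),\qquad x_k:=x_{k-1}+\sqrt{\Delta q_k}\,\frac{z_k}{\|z_k\|}.$$
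Terms with non-positive index of $z$ or negative index of $x$ are omitted. Return $y=x_M$.

Step $k$ needs only the $d$ partial derivatives in $E_k$ at $x_{k-1}$. Those at $x_{k-1-K}$ are known from step $k-K$.

**Lemma 2.2.** As $N\to\infty$ we have $\mathbb E[\mathbf f(y)]\to\sum_k\sqrt{\Delta I_k\,\Delta q_k}$.

*Proof.* The vectors $x_0,z_1,z_2,\dots$ are mutually orthogonal. Hence $x_i\cdot x_j=q_{\min(i,j)}$ and $S_k\perp x_0,\dots,x_{k-1}$. Let $\tau_k^2:=\xi'(q_{k-1})-\xi'(q_{k-1-K})=K\Delta I_k>0$. For $v$ in an orthonormal basis of $S_k$ define
$$\ell_{k,v}:=\tau_k^{-1}\bigl(D\varphi(x_{k-1})-D\varphi(x_{k-1-K})\bigr)v .$$
The algorithm uses nothing but the answers $g_{k,v}=\sqrt N\,z_k\cdot v/\tau_k$ to these previsible queries.

The queries are orthonormal. To see this, compute $\langle\ell_{k,v},\ell_{k',v'}\rangle$ for $k'\le k$ with (1). The terms containing $\xi''$ vanish since $v\perp x_0,\dots,x_{k-1}$. There remain three cases.

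- For $k'=k$ we obtain $v\cdot v'$.
- For $k'\not\equiv k \pmod K$ we have $v\cdot v'=0$.
- For $k'<k$ with $k'\equiv k$, the points $x_j$ in $\ell_{k',v'}$ have $j\le k-1-K$. Then $x_{k-1}\cdot x_j=x_{k-1-K}\cdot x_j$ and the terms cancel.

By Lemma 1.3, $z_k$ is therefore conditionally $\mathcal N(0,\frac{\tau_k^2}N\mathbb I)$ on $S_k$. Since $\dim S_k\ge d-M$, this gives $\mathbb E\|z_k\|\to\tau_k/\sqrt K$. Moreover $\langle\ell_{k,v},\varphi(y)\rangle=\tau_k\,v\cdot y$ by (1). Using Lemma 1.3 once more,
$$\mathbb E[\mathbf f(y)]=\frac1{\sqrt N}\,\mathbb E\sum_{k,v}g_{k,v}\tau_k\,v\cdot y=\sum_k\mathbb E[z_k\cdot y]=\sum_k\sqrt{\Delta q_k}\;\mathbb E\|z_k\| .\qquad∎$$

*Proof of Theorem 1.6 (2) and Theorem 1.7 (2).* Replace the partial derivatives by forward differences with step $h$. A step then costs $d+1$ function values, taken in one round. For small $h$ all evaluation points lie in the ball, as $q_{M-1}<1$. For fixed $N$ the output converges almost surely to $y$ as $h\to0$, because every $z_k$ is almost surely non-zero. By dominated convergence we may choose $h=h_N$ such that $\mathbb E[\mathbf f(y)]$ changes by at most $1/N$.

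For Theorem 1.7 take $d=\min\{r-1,\lfloor\frac{N-1}K\rfloor\}$. For Theorem 1.6 take $d=\lfloor\frac{N-1}K\rfloor$ and $M=\lceil\alpha K\rceil-1$. Then $M(d+1)\le\alpha N$ for large $N$, and $V_{K,M}\to V(\alpha)$ as $K\to\infty$ by Lemma A.1. ∎

## 3 Proof of the upper bound

### 3.1 Sketch of the proof

The posterior mean of $\mathbf f(y)$ is $N^{-1/2}\sum_tg_t\psi_t(y)$ with $\psi_t=\langle\ell_t,\varphi(\cdot)\rangle$. The difficulty is that $y$ depends on the answers $g_t$ in an arbitrary way.

**Idea 1: Revealing a little of the future.** We reveal a very noisy copy $Y$ of the output at time zero. It carries $o(N)$ nats, so the answers remain almost standard normal. Nevertheless each $\psi_t(y)$ becomes, up to a negligible error, a *previsible affine* function of $y$ with slope close to $\beta_t=\nabla\psi_t(y)$.

**Idea 2: Two clocks.** Let $m_t$ be the conditional mean of $y$. Query $t$ then gains at most about $N^{-1/2}\|\beta_t\|\,\|m_t-m_{t-1}\|$. The total gain is thus bounded by $\int\sqrt{dJ\,dq}$, where $J=\frac1N\sum\|\beta_t\|^2$ and $q=\|m_t\|^2$.

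**Idea 3: Each query has rank one.** At time $t$ the matrix $\sum_{s\le t}\beta_s\beta_s^T$ is essentially bounded by $\xi'(q_t)\mathbb I$. Removing the last $j$ queries is a perturbation of rank $j$, so its $(j+1)$-th eigenvalue is at most $\xi'(q_{t-j})$. Summing over the $N$ eigenvalues produces the delay in Definition 1.4.

### 3.2 Reduction to polynomials

Fix $K,M$ and an algorithm with $n=Mr$ orthonormal queries, where $r/N\to1/K$. For $P\in\mathbb N$ let $\varphi^P$ and $\xi^P$ be the truncations of $\varphi$ and $\xi$ to degrees $p\le P$. Define
$$\psi_t(x):=\langle\ell_t,\varphi^P(x)\rangle,\qquad \Phi:=\frac1{\sqrt N}\sum_{t=1}^ng_t\psi_t(y).$$

**Proposition 3.1.** We have $\limsup_N\mathbb E[(\Phi-V_{K,M})_+]\le\sqrt{\xi'(1)/K}$. If the algorithm has $M$ rounds of size $r$, this limit is zero.

*Proof of Theorem 1.6 (1) and Theorem 1.7 (1).* Lemma 1.3, the Cauchy–Schwarz inequality and Bessel's inequality give
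$$\mathbb E|\mathbf f(y)-\Phi|\le\sqrt{\tfrac nN\bigl(\xi(1)-\xi^P(1)\bigr)}+\sqrt{\xi(1)/N}.$$
Letting $N\to\infty$ and then $P\to\infty$ transfers Proposition 3.1 from $\Phi$ to $\mathbf f(y)$. This proves Theorem 1.7 (1). For Theorem 1.6 (1) take $r=\lceil N/K\rceil$ and $M=\lceil\alpha K\rceil$, add unused queries, and let $K\to\infty$ using Lemma A.1. ∎

Truncation only decreases $\xi'(1)$ and the increments $\Delta I_k$, hence also $V_{K,M}$. So in the remainder of this section we write $\varphi,\xi$ for $\varphi^P,\xi^P$. Constants $C$ depend only on $\xi$, $K$ and $M$.

The tensor $\nabla^j\psi_t(x)$ is a sum of boundedly many contractions of components of $\ell_t$ with copies of $x$. Therefore
$$\|\nabla^j\psi_t(x)\|_F\le C\qquad\text{for all }j\ge0,\ \|x\|\le1 .\tag{2}$$

### 3.3 Side information

Let $Z$ be an independent standard normal vector in $\mathbb R^N$, and set
$$\sigma:=N^{-3/8},\qquad Y:=y+\sigma Z,\qquad\beta_t:=\nabla\psi_t(y),\qquad A:=\{\Phi>V_{K,M}\}.$$

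**Lemma 3.2 (Previsible linearization).** There are $c_t\in\mathbb R$ and $\hat b_t\in\mathbb R^N$, both functions of $(\ell_t,Y)$, such that
$$\|\psi_t(y)-c_t-\hat b_t\cdot y\|_{L^2}\le C\sigma^2,\qquad\|\hat b_t-\beta_t\|_{L^4}\le C\sigma .$$

*Proof.* In this proof $\Delta$ is the Laplacian. Let $\hat\psi:=e^{-\sigma^2\Delta/2}\psi_t$, a finite sum, and define
$$\hat b_t:=\nabla\hat\psi(Y),\qquad c_t:=\hat\psi(Y)-\hat b_t\cdot Y+\sigma^2\Delta\hat\psi(Y).$$
Condition on $\mathcal F_n$ and put $u(z):=\hat\psi(y+\sigma z)$. The operator $e^{-\Delta/2}$ maps homogeneous polynomials of degree $j$ into the $j$-th Wiener chaos. Taylor expansion of $\psi_t$ at $y$ thus yields the chaos decomposition $u=\sum_{j\le P}u_j$, where
$$u_0=\psi_t(y),\qquad u_1(z)=\sigma\beta_t\cdot z,\qquad\mathbb E[u_j(Z)^2]=\tfrac{\sigma^{2j}}{j!}\|\nabla^j\psi_t(y)\|_F^2\le C\sigma^{2j}.$$
The Ornstein–Uhlenbeck operator $\mathcal L=\Delta-z\cdot\nabla$ satisfies $\mathcal Lu_j=-ju_j$. Hence
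$$c_t+\hat b_t\cdot y=(u+\mathcal Lu)(Z)=\psi_t(y)+\sum_{j\ge2}(1-j)u_j(Z),$$
which is the first claim. Next, $\hat b_t-\beta_t=\sigma^{-1}\sum_{j\ge2}\nabla u_j(Z)$, and $\mathbb E\|\nabla u_j(Z)\|^2=j\,\mathbb E[u_j(Z)^2]$. This gives the second claim in $L^2$. Gaussian polynomials of degree at most $P$ satisfy $\|\cdot\|_{L^4}\le3^{P/2}\|\cdot\|_{L^2}$ (Janson 1997, Ch. 5). Applying this to each coordinate and using Minkowski's inequality gives the claim in $L^4$. ∎

For a $\sigma$-algebra $\mathcal S$ of side information, define $\mathcal G_t:=\mathcal F_t\vee\mathcal S$ and
$$m_t:=\mathbb E[y\mid\mathcal G_t],\qquad q_k:=\mathbb E\bigl[\|m_{kr}\|^2\mid\mathcal G_0\bigr],\qquad a_k:=\mathbb E[\xi'(y\cdot y')\mid\mathcal G_{kr}].$$
Here $y'$ is a conditionally independent copy of $y$ given $\mathcal G_{kr}$. Note that $0\le q_0\le\dots\le q_M\le1$ and $0\le a_k\le\xi'(1)$.

The next lemma is a variant of the pinning argument (Montanari 2008; Raghavendra and Tan 2012; for Gaussian observations see Eldan 2020). We write $\mathrm{MI}$ for mutual information.

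**Lemma 3.3 (Pinning).** For every $\eta>0$ there is $\mathcal S\supseteq\sigma(Y,\mathbf 1_A)$ such that
$$\mathrm{MI}(\mathcal S;\mathcal F_n)\le\tfrac1{2\sigma^2}+C_\eta\qquad\text{and}\qquad\mathbb E|a_k-\xi'(q_k)|\le\eta\quad\text{for }0\le k\le M,$$
where $C_\eta$ does not depend on $N$.

*Proof.* Let $\delta\in(0,1)$ and let $Z_0,Z_1,\dots$ be further independent standard normal vectors. Starting from $\mathcal S_0:=\sigma(Y,\mathbf 1_A)$, define
$$m^i_k:=\mathbb E[y\mid\mathcal F_{kr}\vee\mathcal S_i],\qquad\mathcal S_{i+1}:=\mathcal S_i\vee\sigma\Bigl(y+Z_i,\ \bigl(\lfloor\|m^i_k\|^2/\delta\rfloor\bigr)_{k\le M}\Bigr).$$
We have $\mathrm{MI}(\mathcal S_0;\mathcal F_n)\le\frac1{2\sigma^2}+\log2$, and each step adds at most $\frac12+(M+1)\log(1+1/\delta)$. The sequence $\sum_k\mathbb E\|m_k^i\|^2$ is non-decreasing in $i$ and bounded by $M+1$. So for some $i\le2(M+1)/\delta^2$,
$$\sum_k\Bigl(\mathbb E\|m_k^{i+1}-m_k^i\|^2+\mathbb E\|m_k^{i+2}-m_k^{i+1}\|^2\Bigr)\le\delta^2.\tag{3}$$
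Set $\mathcal S:=\mathcal S_{i+1}$, so that $m_{kr}=m^{i+1}_k$.

By (3), $\|m_{kr}\|^2$ is within $3\delta$ in $L^1$ of the $\mathcal G_0$-measurable variable $\delta\lfloor\|m^i_k\|^2/\delta\rfloor$. Hence $\mathbb E\bigl|\|m_{kr}\|^2-q_k\bigr|\le6\delta$.

Let $\Sigma$ be the covariance matrix of $y$ given $\mathcal G_{kr}$, so $\operatorname{tr}\Sigma\le1$. Linear regression on $y+Z_{i+1}$ reduces the mean squared error by $\operatorname{tr}\bigl(\Sigma^2(\Sigma+\mathbb I)^{-1}\bigr)\ge\frac12\|\Sigma\|_F^2$. The estimator $m_k^{i+2}$ does at least as well, so (3) implies $\mathbb E\|\Sigma\|_F^2\le2\delta^2$. The conditional second moment of $y\cdot y'-\|m_{kr}\|^2$ equals
$$\|\Sigma\|_F^2+2m_{kr}^T\Sigma\, m_{kr}\le3\|\Sigma\|_F .$$
As $|\xi''|\le\xi''(1)$ on $[-1,1]$, we obtain $\mathbb E|a_k-\xi'(q_k)|\le\xi''(1)(6\delta+3\sqrt\delta)$. Choose $\delta$ small. ∎

Fix $\eta$ and this $\mathcal S$. Let $\mu_t$ and $s_t$ be the mean and standard deviation of $g_t$ given $\mathcal G_{t-1}$.

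**Lemma 3.4 (The answers remain almost standard).** $\sum_t\mathbb E[\mu_t^2+(s_t-1)^2]=O(N^{3/4})$.

*Proof.* A law with mean $\mu$ and variance $s^2$ has relative entropy at least
$$\tfrac12(\mu^2+s^2-1-2\log s)\ge\tfrac12\bigl(\mu^2+(s-1)^2\bigr)$$
with respect to $\mathcal N(0,1)$. By Lemma 1.3, the expected relative entropy of the law of $g_t$ given $\mathcal G_{t-1}$ is $\mathrm{MI}(g_t;\mathcal S\mid\mathcal F_{t-1})$. By the chain rule these terms sum to at most $\mathrm{MI}(\mathcal S;\mathcal F_n)$. ∎

### 3.4 Proof of Proposition 3.1

Define the $\mathcal G_0$-measurable sequence
$$J_k:=\frac1N\,\mathbb E\Bigl[\sum_{t\le kr}\|\beta_t\|^2\Bigm|\mathcal G_0\Bigr],\qquad 0\le k\le M.$$

**Step 1: The gain is controlled by the two clocks.** We claim that
$$\mathbb E[\mathbf 1_A\Phi]\le\mathbb E\Bigl[\mathbf 1_A\sum_{k=1}^M\sqrt{\Delta J_k\,\Delta q_k}\Bigr]+o(1).\tag{4}$$

Let $\tilde g_t:=g_t-\mu_t$. Bessel's inequality gives $\sum_t\psi_t(y)^2\le\xi(1)$. By Lemma 3.4, replacing $g_t$ by $\tilde g_t$ in $\Phi$ therefore costs $O(N^{-1/8})$ in $L^1$. By Lemma 3.2, replacing $\psi_t(y)$ by $c_t+\hat b_t\cdot y$ costs another $Cn\sigma^2/\sqrt N=O(N^{-1/4})$.

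The variables $\mathbf 1_A$, $c_t$ and $\hat b_t$ are $\mathcal G_{t-1}$-measurable, while $\tilde g_t$ is $\mathcal G_t$-measurable and centered given $\mathcal G_{t-1}$. Thus
$$\mathbb E\bigl[\mathbf 1_A\tilde g_t(c_t+\hat b_t\cdot y)\bigr]=\mathbb E\bigl[\mathbf 1_A\tilde g_t\,\hat b_t\cdot\Delta m_t\bigr].$$

Let $b_t:=\mathbb E[\beta_t\mid\mathcal G_{t-1}]$. Then $\|b_t\|\le C$ by (2), and $\|\hat b_t-b_t\|_{L^4}\le C\sigma$ by Jensen's inequality. We also have $\|\tilde g_t\|_{L^4}\le C$ and $\sum_t\mathbb E\|\Delta m_t\|^2\le1$. By Hölder's inequality, replacing $\hat b_t$ by $b_t$ costs at most
$$\frac{C\sigma}{\sqrt N}\sum_t\|\Delta m_t\|_{L^2}\le C\sigma\sqrt{n/N}=o(1).$$

With $\omega_t^2:=\mathbb E[\|\Delta m_t\|^2\mid\mathcal G_{t-1}]$, the Cauchy–Schwarz inequality gives
$$\mathbb E[\tilde g_t\,b_t\cdot\Delta m_t\mid\mathcal G_{t-1}]\le s_t\|b_t\|\omega_t\le\|b_t\|\omega_t+C|s_t-1|\,\omega_t .$$
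By Lemma 3.4 the last term contributes $O(N^{-1/8})$ in total. So far we have shown
$$\mathbb E[\mathbf 1_A\Phi]\le\frac1{\sqrt N}\,\mathbb E\Bigl[\mathbf 1_A\sum_t\|b_t\|\omega_t\Bigr]+o(1).$$
Finally, consider the sum over $(k-1)r<t\le kr$ conditionally on $\mathcal G_0$. There $\sum_t\|b_t\|^2$ has mean at most $N\Delta J_k$ by Jensen's inequality, and $\sum_t\omega_t^2$ has mean $\Delta q_k$. One more application of Cauchy–Schwarz proves (4).

**Step 2: A bound in every subspace.** Let $B_j$ be the matrix with columns $\beta_1,\dots,\beta_{jr}$. Put $j^*:=j-1$ if the algorithm works in rounds of size $r$, and $j^*:=j$ otherwise. In both cases $\ell_t$ and $\hat b_t$ are $\mathcal G_{j^*r}$-measurable for $t\le jr$. Hence $\bar B_j:=\mathbb E[B_j\mid\mathcal G_{j^*r}]$ satisfies
$$\mathbb E\|B_j-\bar B_j\|_F^2\le\sum_{t\le jr}\mathbb E\|\beta_t-\hat b_t\|^2\le CN\sigma^2 .$$

Let $\bar D:=\mathbb E[D\varphi(y)\mid\mathcal G_{j^*r}]$. For $w\in\mathbb R^N$ the entries of $\bar B_j^Tw$ are $\langle\ell_t,\bar Dw\rangle$. By Bessel's inequality and (1),
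$$\begin{aligned}\|\bar B_j^Tw\|^2\le\|\bar Dw\|^2&=\mathbb E\bigl[\xi'(y\cdot y')\|w\|^2+\xi''(y\cdot y')(y\cdot w)(y'\cdot w)\mid\mathcal G_{j^*r}\bigr]\\&\le a_{j^*}\|w\|^2+\xi''(1)\,w^T\,\mathbb E[yy^T\mid\mathcal G_{j^*r}]\,w .\end{aligned}$$
Sum this over an orthonormal basis of a subspace. We find that simultaneously for all orthogonal projections $\Pi$,
$$\|\Pi B_j\|_F^2\le a_{j^*}\operatorname{rank}\Pi+R_j,\qquad R_j:=\xi''(1)+2\|B_j\|_F\|B_j-\bar B_j\|_F .\tag{5}$$
Since $\|B_j\|_F\le C\sqrt N$ by (2), we have $\mathbb E[R_j]\le CN\sigma=o(N)$.

**Step 3: The delay.** Fix $k$ and an outcome. Choose subspaces $\{0\}=L_0\subseteq L_1\subseteq\dots\subseteq L_K=\mathbb R^N$ such that, for $i<K$,
$$\dim L_i=\min\{ir,N\}\qquad\text{and}\qquad\beta_t\in L_i\ \text{ whenever }(k-i)r<t\le kr .$$
Let $\Pi_i$ be the projection onto $L_{i+1}\cap L_i^\perp$. Its rank is at most $N/K+o(N)$, and it annihilates the last $ir$ columns of $B_k$. By (5),
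$$\|B_k\|_F^2=\sum_{i<\min\{K,k\}}\|\Pi_iB_{k-i}\|_F^2\le\sum_{i<\min\{K,k\}}\Bigl(\bigl(\tfrac NK+o(N)\bigr)a_{(k-i)^*}+R_{k-i}\Bigr).$$
Take conditional expectations given $\mathcal G_0$ and use Lemma 3.3. This yields a $\mathcal G_0$-measurable $\zeta\ge0$ with $\mathbb E[\zeta]\le M\eta+o(1)$ such that
$$J_k\le\frac1K\sum_{i<\min\{K,k\}}\xi'\bigl(q_{(k-i)^*}\bigr)+\zeta\le I_k(q)+\kappa+\zeta\qquad\text{for all }k .$$
Here $\kappa=0$ for algorithms that work in rounds, and $\kappa=\xi'(1)/K$ otherwise.

**Step 4: Conclusion.** By Lemma A.2 the sum in (4) is at most $V_{K,M}+\sqrt\kappa+\sqrt\zeta$. Therefore
$$\mathbb E[(\Phi-V_{K,M})_+]=\mathbb E[\mathbf 1_A\Phi]-\mathbb P(A)V_{K,M}\le\sqrt\kappa+\sqrt{M\eta}+o(1).$$
As $\eta$ was arbitrary, the proposition follows. ∎

## 4 Outlook

Our results identify the optimum and one method that attains it. They do not analyze the particular algorithms of Wu et al. (2023) or Doumont et al. (2025). The following cases remain open.

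1. **Noisy evaluations.** The upper bound stays valid, since an algorithm can add noise itself. Finite differences lose their accuracy, however, so we expect a smaller optimum.
2. **Other domains.** The optimum on the cube is not determined here. Nor is the optimum for algorithms of order zero confined to the sphere, because our algorithm evaluates $\mathbf f$ at interior points.
3. **Other stationary kernels.** Corollary 1.5 uses that the squared exponential kernel is a dot product kernel up to a radial factor. Matérn kernels do not have this form.

## Appendix

### A.1 Two lemmas on the variational problem

**Lemma A.1 (Discretization).** We have $|V_{K,M}-V(M/K)|\le\sqrt{2\xi'(1)/K}$. For $\alpha\le\alpha'$ we have $0\le V(\alpha')-V(\alpha)\le\sqrt{(\alpha'-\alpha)\xi'(1)}$.

*Proof.* Let $q$ be admissible on $[0,M/K]$. Put $q_k:=q(k/K)$, $a(s):=\xi'(q(s))$ and $\underline a(s):=a(\lfloor Ks\rfloor/K)$. By monotonicity $\int|a-\underline a|\le\xi'(1)/K$. We use $|\sqrt u-\sqrt v|\le\sqrt{|u-v|}$, the Cauchy–Schwarz inequality and $\int q'\le1$. They show that replacing $a$ by $\underline a$ changes the objective by at most $\sqrt{2\xi'(1)/K}$.

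On the $k$-th interval of length $1/K$ we have $\underline a(s)-\underline a(s-1)=K\Delta I_k$. The modified objective is therefore at most $\sum_k\sqrt{\Delta I_k\Delta q_k}$, with equality for piecewise linear $q$. This proves the first claim. For the second, extend $q$ by a constant, respectively restrict $q$ to $[0,\alpha]$ and apply Cauchy–Schwarz on $[\alpha,\alpha']$. ∎

**Lemma A.2 (Waiting does not pay).** Let $0\le q_0\le\dots\le q_M\le1$, $0=J_0\le\dots\le J_M$ and $\zeta\ge0$. If $J_k\le I_k(q)+\zeta$ for all $k$, then $\sum_k\sqrt{\Delta J_k\Delta q_k}\le V_{K,M}+\sqrt\zeta$.

*Proof.* For $u\ge0$ let $Q(u)$ be the greatest height of the polygon through the points $(J_k,q_k)$ over $[0,u]$. Then $Q$ is non-decreasing, $Q(J_k)\ge q_k$, and the sum to be bounded equals $\int_0^{J_M}\sqrt{Q'}$.

Define $\tilde q_k:=Q(I_k(\tilde q)+\zeta)$ recursively. This is possible because $I_k$ only involves indices below $k$. By induction $\tilde q$ is non-decreasing and $I_k(\tilde q)\ge I_k(q)$, so that $\tilde q_k\ge Q(J_k)\ge q_k$. Applying Cauchy–Schwarz on each interval,
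$$V_{K,M}\ge\sum_k\sqrt{\Delta I_k(\tilde q)\,\Delta\tilde q_k}\ge\int_\zeta^{I_M(\tilde q)+\zeta}\sqrt{Q'}\ge\int_0^{J_M}\sqrt{Q'}-\sqrt\zeta .\qquad∎$$

### A.2 Proof of Proposition 1.8

Write $a(s):=\xi'(q(s))$ and $e(s):=q'(s)(a(s)-a(s-1))$.

**Part 1.** Let $\Xi:=\xi(1)-\xi(0)$. Then
$$\int_0^\alpha e=\xi(q(\alpha))-\xi(q(0))-\int_0^\alpha q'(s)a(s-1)\,ds\le\Xi ,$$
so $V(\alpha)\le\sqrt{\alpha\Xi}$ by Cauchy–Schwarz. For $\alpha\le1$, equality holds for the function $\bar q$ defined by $\xi(\bar q(s))=\xi(0)+s\Xi/\alpha$.

Let $\alpha>1$ and suppose that a sequence of admissible $q$ approaches the bound. Then $\sqrt e\to\sqrt{\Xi/\alpha}$ in $L^2$, $q(0)\to0$ and $\int q'(s)a(s-1)\,ds\to0$. Hence $q\to\bar q$ pointwise. But for $1<s_0<\alpha$ the last integral is at least $\xi'(q(s_0-1))\,(q(\alpha)-q(s_0))$, which has a positive limit. This is a contradiction.

**Part 2.** Let $h$ be linear on $[0,q_*]$ with $h(0)=0$ and equal to $\xi'$ on $[q_*,1]$. Then $h$ is convex, $h\le\xi'$ and $\mathrm{ALG}=\int_0^1\sqrt{h'}$.

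For the upper bound let $w:=(h'+\epsilon)^{-1/2}$. It is non-increasing and constant on $[0,q_*]$, so $w(u)=\nu([u,1])$ for a measure $\nu$ on $[q_*,1]$. The function $I(s):=\int_{s-1}^sa$ satisfies $I(0)=0$, $I\le\xi'(q)$ and $e=q'I'$. Thus $\int\mathbf 1_{\{q(s)\le v\}}I'(s)\,ds\le\xi'(v)=h(v)$ for $v\ge q_*$, and
$$2\int\sqrt e\le\int w(q)I'+\int\frac{q'}{w(q)}\le\int h\,d\nu+\int_0^1\frac1w=\int_0^1\Bigl(wh'+\frac1w\Bigr).$$
Letting $\epsilon\to0$ gives $V(\alpha)\le\mathrm{ALG}$.

For the lower bound apply Lemma A.2 with $K=1$, $\zeta=0$, $q_k=k/M$ and $J_k=h(q_{k-1})$ for $k\ge1$. It shows $\liminf_MV_{1,M}\ge\int_0^1\sqrt{h'}$. Theorems 1.6 and 1.7 imply $V(M)\ge V_{1,M}$.

**Part 3.** With $u_0^2=q_0$ and $u_k^2=\Delta q_k$, the value $V_{1,M}$ is the maximum of $\sqrt2\sum_ku_{k-1}u_k$ over $\sum_k u_k^2\le1$. This is $\sqrt2\cos\frac\pi{M+2}$.

For the asymptotics of $V$, set $q(s):=0$ for $s<0$, so that $e(s)=2q'(s)(q(s)-q(s-1))$. For every positive function $w$ on $[0,\alpha+1]$, the inequality of arithmetic and geometric means and Fubini's theorem give
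$$\int_0^\alpha\sqrt e\le\frac1{\sqrt2}\,\sup_{0\le u\le\alpha}\Bigl(w(u)+\int_u^{u+1}\frac{ds}{w(s)}\Bigr).$$
Take $c=\alpha^{3/4}$, $\theta=\frac\pi{\alpha+2c}$ and $w(s)=\sin(\theta(s+c-\frac12))/\sin(\theta(s+c))$. By the addition formulas, the bracket equals
$$2\cos\tfrac\theta2+\sin\tfrac\theta2\int_{-1/2}^{1/2}\bigl[\cot(\theta(u+c+t))-\cot(\theta(u+c))\bigr]dt=2\cos\tfrac\theta2+O(c^{-3}),$$
where the error bound is that of the midpoint rule. Hence $V(\alpha)\le\sqrt2\,(1-\frac{\pi^2}{8\alpha^2})+o(\alpha^{-2})$.

Conversely, let $\theta=\pi/\alpha$, $q(0)=0$ and $q'(s)=\frac2\alpha\sin^2(\theta s)$. Put $v(s):=\sin(\theta(s-\frac12))$ and $\lambda:=1-\frac{\sin\theta}\theta\sim\frac{\theta^2}6$. For $s\ge1$ we have $q(s)-q(s-1)=\frac2\alpha B$ with $B:=v^2+\lambda(\frac12-v^2)$. Therefore
$$V(\alpha)\ge\frac{2\sqrt2}\alpha\int_1^\alpha\Bigl(\sin(\theta s)\,v+\lambda\bigl(\tfrac12-v^2\bigr)\frac{\sin(\theta s)}{\sqrt B+v}\Bigr)ds .$$
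The first term integrates to $\frac\alpha2\cos\frac\theta2+O(\theta^2)$. The quotient in the second term is bounded, because $\sin(\theta s)\le v+\theta/2$ and $B\ge\lambda/2$. It tends to $\frac12$ for fixed $\theta s\in(0,\pi)$. Since $\int_0^\pi(\frac12-\sin^2x)\,dx=0$, the second term integrates to $o(\theta)$ by dominated convergence. This gives the matching lower bound. ∎

### A.3 Proof of Corollary 1.5

We may write $\mathbf g(x)=\langle G,\tilde\varphi(x)\rangle$ with $\tilde\varphi(x)=e^{-\|x\|^2/2}(x^{\otimes p}/\sqrt{p!})_{p\ge0}$. This map is $1$-Lipschitz. For $0<\varrho\le\rho$, the function
$$x\mapsto N^{-1/2}e^{\varrho^2(\|x\|^2-1)/2}\,\mathbf g(\varrho x)$$
is that of Definition 1.1 for $\xi_\varrho(t)=e^{\varrho^2(t-1)}$. On the unit sphere it equals $N^{-1/2}\mathbf g(\varrho x)$. Theorem 1.6 (2) with $\varrho=\rho$ therefore gives the lower bound.

The substitution $u=\varrho^2(1-q)$ turns the objective for $\xi_\varrho$ into $\int\sqrt{-u'(s)(e^{-u(s)}-e^{-u(s-1)})}\,ds$, where $u$ takes values in $[0,\varrho^2]$. So the value is non-decreasing in $\varrho$.

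For the upper bound, round $\|y\|$ to one of the radii $\rho/L,2\rho/L,\dots,\rho$ and keep the direction of $y$. By Lemma 1.3 this changes $N^{-1/2}\mathbf g(y)$ by at most $\sqrt{(n+1)/N}\,\rho/L$ in $L^1$. Evaluations of $\mathbf g$ are linear queries of $G$, so Theorem 1.6 (1) applies to the direction of $y$ for each of the $L$ radii. Let $N\to\infty$ and then $L\to\infty$. The explicit values follow from Proposition 1.8, where $q_*=\rho^{-2}$ for $\rho\ge1$. ∎
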